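\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{theor}{Theorem}[section]
\newtheorem{corol}[theor]{Corollary}
\newtheorem{propo}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\AAA}{{\sf A}}
\newcommand{\SSS}{{\sf S}}
\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\e}{\epsilon}

\begin{document}
\title[The sharp threshold in the probabilistic Waring problem]{The sharp threshold in the probabilistic Waring problem for finite simple groups}
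\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell\ge2$ and $1\le p\le\infty$. We prove that all products of $N$ pairwise disjoint non-trivial words of length at most $\ell$ are almost uniform on finite simple groups in the $L^p$ norm if and only if $N\ge2$ and $N>(\ell+1)(1-1/p)$. In particular the $L^\infty$ Waring number, for which Larsen, Shalev and Tiep gave the bound $2\cdot10^{18}\ell^4$, is exactly $\ell+2$.

For groups of a fixed Lie type we obtain a threshold which depends only on the Coxeter number, and which is optimal when the Weyl group contains $-1$. Applications to Fourier coefficients of word measures and to flatness of word maps are given.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A word $w$ in the free group $F_d$ defines a map $w\colon G^d\to G$ for every group $G$. For finite $G$, let $p_{w,G}$ be the image of the uniform distribution under this map, and let $U_G$ be the uniform distribution on $G$. For a function $f$ on $G$ put
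\[
\|f\|_p=\Bigl(|G|^{p-1}\sum_{g\in G}|f(g)|^p\Bigr)^{1/p},\qquad \|f\|_\infty=|G|\max_{g\in G}|f(g)|.
\]
We call $w$ \emph{almost uniform in $L^p$} on a family of groups if $\|p_{w,G}-U_G\|_p\to0$ as $|G|\to\infty$ in the family. Simple groups are understood to be non-abelian, and words are \emph{disjoint} if they have no variable in common.

Larsen, Shalev and Tiep proved that a product of two disjoint non-trivial words is almost uniform in $L^1$ on finite simple groups \cite[Theorem 1]{LST}. They also proved that a product of $N$ pairwise disjoint non-trivial words of length at most $\ell$ is almost uniform in $L^\infty$ once $N\ge2\cdot10^{18}\ell^4$ \cite[Theorem 4]{LST}. Their argument gives $O(\ell^2)$ for classical groups of large rank, and power words show that about $\ell$ factors are needed. The recent accounts in \cite{BG} and \cite{AGKL} record these same orders of magnitude; the latter paper proves a bound $O(\ell^2)$ for compact Lie groups of large rank.

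Our main result determines the number of factors exactly, for every length and every norm.

\begin{thm}\label{main}
Let $\ell\ge2$ and $N\ge1$ be integers, and let $1\le p\le\infty$. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item Every product of $N$ pairwise disjoint non-trivial words of length at most $\ell$ is almost uniform in $L^p$ on finite simple groups.
\item The word $x_1^\ell\cdots x_N^\ell$ is almost uniform in $L^p$ on finite simple groups.
\item $N\ge2$ and $N>(\ell+1)(1-1/p)$.
\end{enumerate}
\end{thm}

Thus $\ell+2$ words always suffice in $L^\infty$, and $\ell+1$ do not. Two words always suffice in $L^p$ precisely when $p<(\ell+1)/(\ell-1)$. The obstruction comes from the groups $\PSL_\ell(q)$, so the exact answer is governed by groups of bounded rank.

In bounded rank there is also a threshold independent of the length. If $\Phi$ is an irreducible root system with Coxeter number $h$, put $\beta(\Phi)=h+1$ if the Weyl group contains $-1$, and $\beta(\Phi)=2h+3$ otherwise.

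\begin{thm}\label{coxeter}
Consider the finite simple groups of a fixed Lie type, twisted or not, whose algebraic group has root system $\Phi$. Let $N\ge2$ and $1\le p\le\infty$.
\begin{enumerate}[\rm(i)]
\item If $N>\beta(\Phi)(1-1/p)$, then every product of $N$ pairwise disjoint non-trivial words is almost uniform in $L^p$ on these groups.
\item If $N\le(h+1)(1-1/p)$, then some such product is not.
\end{enumerate}
\end{thm}

For $p=\infty$ and rank $r$, the bound in \cite[Proposition 6.10]{LST} is $(2r+1)^2$. Theorem \ref{coxeter} is optimal except possibly for $A_r$ $(r\ge2)$, $D_{2m+1}$ and $E_6$, where we do not know whether $\beta(\Phi)$ can be lowered to $h+1$. It also shows that $\PSL_2$ is the only Lie type on which all products of two disjoint non-trivial words are almost uniform in $L^2$. This answers, for families of fixed Lie type, a question raised in \cite[\S1]{LST}.

Both theorems come from an estimate for a single word. For a conjugation invariant measure $\nu$ on $G$ and $\chi\in\Irr(G)$, put
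\[
\hat\nu(\chi)=\sum_{g\in G}\nu(g)\frac{\chi(g)}{\chi(1)},\qquad K(\nu)=\sum_{\chi\in\Irr(G)}\chi(1)^2|\hat\nu(\chi)|^3 .
\]
For an invariant probability measure $\mu$, define
\[
E_s(\mu)=\inf\sum_t\alpha_tK(\nu_t)^{1/s},
\]
the infimum being over all expressions $\mu=\sum_t\alpha_t\nu_t$ of $\mu$ as a convex combination of invariant probability measures. This quantity does not increase when $s$ increases or when $\mu$ is pushed to a quotient group.

\begin{thm}\label{energy}
Let $\ell\ge2$ and $s>\ell+1$. There is a constant $C(\ell,s)$ such that $E_s(p_{w,G})\le C(\ell,s)$ for every non-trivial word $w$ of length at most $\ell$ and every finite simple group $G$.
\end{thm}

The proof uses the classification of finite simple groups. In bounded rank we degenerate the algebraic group to Vinberg's asymptotic semigroup \cite{Vi}. There, a word value with a large centralizer forces certain pairs of flags into special position.

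In large rank we count homomorphisms from a fixed module into the natural module. This refines the trajectory method of \cite{LS2,LST,EJ}, and such counts were studied for modules of fixed dimension in \cite{EPS}. We use Friedman's sheaves on graphs \cite{Fr} and the stackings of Louder and Wilton \cite{LW}; see \cite{ST} for related linear results. The character bounds we need are those of \cite{GLT} and \cite{LS1}. For power words on symmetric groups, sharp Fourier estimates go back to \cite{MSP}.

Section 2 contains the geometric estimate. Sections 3, 4 and 5 prove Theorem \ref{energy} for groups of bounded rank, classical groups of large rank and alternating groups, respectively. Theorems \ref{main} and \ref{coxeter} are deduced in Section 6, and applications are given in Section 7.

We fix some conventions. Conjugate words induce the same measure, so in Sections 2--5 the word $w$ is non-trivial and cyclically reduced, has length $\ell$, and involves all $d$ generators. Let $\ell_x$ be the number of occurrences of $x^{\pm1}$ in $w$, and put $\ell^*=\max_x\ell_x$. If some $\ell_x$ equals $1$, then $p_{w,G}=U_G$ and $E_s(p_{w,G})=1$. Otherwise
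\begin{equation}\label{dichotomy}
w=x^{\pm\ell}\quad\text{or}\quad \ell^*\le\ell-2 .
\end{equation}

Write $\zeta_G(t)=\sum_{\chi}\chi(1)^{-t}$. We use three results of Liebeck and Shalev. For quasisimple groups of fixed Lie type, $\zeta_G(t)\to1$ if $t>2/h$. For any $t>0$, the same holds over all quasisimple groups of Lie type of sufficiently large rank \cite[Theorems 1.1 and 1.2]{LiSh2}. Finally, $\zeta_{\SSS_n}(t)$ is bounded for each $t>0$ \cite[Theorem 2.6]{LiSh1}.

\section{Geometric methods}

Let $\bG$ be a simply connected simple algebraic group over an algebraically closed field $\Bbbk$, with root system $\Phi$, rank $r$ and Coxeter number $h$. Let $\alpha_i$ and $\omega_i$ be the simple roots and the fundamental weights, and let $\rho_i\colon\bG\to\GL(V_i)$ be irreducible with highest weight $\omega_i$. Define $i^*$ by $V_i^*\cong V_{i^*}$.

Let $\delta$ be the number of two-element orbits of $i\mapsto i^*$. Thus $\delta=0$ if $-1$ is in the Weyl group, and $\delta\le2$ outside type $A$. Put
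\[
\pi=(\tr\rho_i)_i\colon\bG\to\mathbb A^r,\qquad \iota(g)=\dim C_{\bG}(g)-r .
\]

\begin{theor}\label{geometry}
Let $Z\subseteq\bG^d$ be closed and irreducible of codimension $c$. Let $\iota_Z=\min_{z\in Z}\iota(w(z))$, and let $b$ be the codimension of the closure of $\pi(w(Z))$ in $\mathbb A^r$. Then
\[
\iota_Z\le\ell^*c,\qquad \iota_Z\le h\min(2c,c+\delta),\qquad b\le c+\delta .
\]
\end{theor}

For $w=x^\ell$, the first inequality includes the bound $\dim C_\bG(g)\ge|\Phi|/\ell$ for $g^\ell=1$; compare \cite{La,Re}.

We first describe the degeneration. Let $\lambda$ be the sum of the positive coroots, and put $n_i=\langle\omega_i,\lambda\rangle$, so that $n_i=n_{i^*}>0$. Let $a>0$, and let $\mu$ be a rational coweight with $\langle\omega_j,\mu\rangle\le an_j$ for all $j$. Then
\begin{equation}\label{gap}
\langle\omega_i,\mu\rangle=an_i\quad\Longrightarrow\quad\langle\alpha_i,\mu\rangle>0 .
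\end{equation}
Indeed, $a\lambda-\mu$ is then a non-negative combination of simple coroots other than $\alpha_i^\vee$, so $\langle\alpha_i,a\lambda-\mu\rangle\le0$.

Identify $\bG$ with its image in $\cM=\bigoplus_i\mathrm{End}(V_i)$, which is closed. For $t\in\Bbbk$ and $m\in\cM$ put $t\cdot m=(t^{n_i}m_i)_i$. Inversion on $\bG$ extends to a linear map $m\mapsto m^\vee$ commuting with this scaling, where $(m^\vee)_i$ is the transpose of $m_{i^*}$.

For $J\subseteq\{1,\ldots,r\}$, let $e_J\in\cM$ have $i$th component $0$ if $i\in J$, and the projection onto the highest weight space otherwise. Put $O_J=\bG e_J\bG$.

\begin{lem}\label{cone}
Let $Z_0$ be the fiber over $t=0$ of the closure of
\[
\{(t\cdot z,t): z\in Z,\ t\ne0\}\subseteq\cM^d\times\mathbb A^1 .
\]
Then $Z_0$ is non-empty, has pure dimension $\dim Z$, and lies in $(\bigcup_JO_J)^d$.
\end{lem}

\begin{proof}
The closure is irreducible of dimension $\dim Z+1$, and $0\in Z_0$. This gives the first two assertions. By choosing a curve, every point of $Z_0$ can be written as the value at $\tau=0$ of $t\cdot z$, where $z\in Z(\Bbbk((\tau)))$ and $t\in\Bbbk[[\tau]]$ has valuation $a>0$.

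Let $g$ be a coordinate of $z$. By the Cartan decomposition, $g=k\mu(\tau)^{-1}k'$ with $k,k'\in\bG(\Bbbk[[\tau]])$ and $\mu$ dominant. Since $t^{n_i}\rho_i(g)$ is integral, $\langle\omega_i,\mu\rangle\le an_i$. If this inequality is strict, the $i$th component of the limit is $0$.

Otherwise $\langle\alpha_i,\mu\rangle>0$ by \eqref{gap}. All weights of $V_i$ other than $\omega_i$ are at most $\omega_i-\alpha_i$, so the $i$th component of the limit is a non-zero multiple of that of $k(0)e_\emptyset k'(0)$. The scalars can be absorbed into the maximal torus.
\end{proof}

Let $\bG\times\bG$ act on $\cM$ by $m\mapsto gmg'^{-1}$. The stabilizer of $e_J$ consists of the pairs $(g,g')$ in the product $P_J\times P_J^-$ of opposite standard parabolic subgroups such that $\omega_i(g)=\omega_i(g')$ for all $i\notin J$.

Hence each $m\in O_J$ determines two parabolic subgroups $P(m)$, $P'(m)$, together with homomorphisms from both onto a torus $A(m)$ of dimension $r-|J|$. These homomorphisms are surjective on every maximal torus, and the stabilizer of $m$ is the fiber product of $P(m)$ and $P'(m)$ over $A(m)$. Passing to $m^\vee\in O_{J^*}$ interchanges $P(m)$ and $P'(m)$. If $\Delta_J\ge|J|$ is the dimension of the derived group of a Levi factor of $P_J$, then
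\begin{equation}\label{dims}
\begin{gathered}
2\dim P(m)=2\dim P'(m)=\dim\bG+\Delta_J+\dim A(m),\\
\dim O_J=\dim\bG-\Delta_J .
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{geometry}]
(a) Fix a component $Z_1$ of $Z_0$. Its general point $m=(m_x)$ lies in a fixed product $\prod_xO_{J_x}$. The map $m\mapsto(P(m_x),P'(m_x))_x$ sends this product onto a product $\cF=\prod_a\cF_a$ of $2d$ flag varieties, with fibers of constant dimension. Let $\Omega$ be the closure of the image of $Z_1\cap\prod_xO_{J_x}$. By \eqref{dims},
\[
c\ge\sum_x\Delta_{J_x}+\operatorname{codim}_\cF\Omega .
\]

The class of $\Omega$ is numerically non-zero, and Schubert classes span the Chow group of $\cF$. So there are Schubert varieties $X_a\subseteq\cF_a$, with $\sum_a\dim X_a=\operatorname{codim}\Omega$, such that $\Omega$ meets every translate $\prod_ag_aX_a$. For a generator $x$ with corresponding factors $a,a'$, put $c_x=\Delta_{J_x}+\dim X_a+\dim X_{a'}$. Then $\sum_xc_x\le c$.

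Write $w=y_1\cdots y_\ell$, with indices modulo $\ell$. Put $m^{(k)}=m_x$ if $y_k=x$, and $m^{(k)}=m_x^\vee$ if $y_k=x^{-1}$. The subgroups $P'(m^{(k-1)})$ and $P(m^{(k)})$ are two coordinates $a(k),b(k)$ of the image of $m$ in $\cF$. Since $w$ is cyclically reduced, $a(k)\ne b(k)$. Each of the two factors belonging to $x$ occurs $\ell_x$ times among the $a(k)$ and $b(k)$.

The projection of $\Omega$ to $\cF_{a(k)}\times\cF_{b(k)}$ meets all translates of $X_{a(k)}\times X_{b(k)}$. By Kleiman's theorem \cite{Kl}, its codimension is at most $\dim X_{a(k)}+\dim X_{b(k)}$. As $\bG$ has finitely many orbits on $\cF_{a(k)}\times\cF_{b(k)}$, the codimension $\gamma_k$ of the orbit of $(P'(m^{(k-1)}),P(m^{(k)}))$, for general $m$, satisfies
\begin{equation}\label{gamma}
\gamma_k\le\dim X_{a(k)}+\dim X_{b(k)} .
\end{equation}

(b) Let $\bG^\ell$ act on $\cM^\ell$ by $(u_k)_k\mapsto(g_ku_kg_{k+1}^{-1})_k$. For $z\in Z$ and $t\neq0$, the stabilizer of $((t\cdot z)^{(k)})_k$ has dimension $\dim C_\bG(w(z))$. By semicontinuity, the stabilizer of $(m^{(k)})_k$ has dimension at least $r+\iota_Z$.

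Put $H_k=P'(m^{(k-1)})\cap P(m^{(k)})$. The stabilizer is the kernel of the homomorphism $\prod_kH_k\to\prod_kA(m^{(k)})$ whose $k$th component is the ratio of the images of $g_k$ and $g_{k+1}$. Each $H_k$ contains a maximal torus. Choosing $g_2,\ldots,g_\ell$ in turn, we can therefore prescribe the first $\ell-1$ components, so the image has codimension at most $r$.

Now $\dim H_k=\dim P'(m^{(k-1)})+\dim P(m^{(k)})-\dim\bG+\gamma_k$. Using \eqref{dims}, we get
\[
r+\iota_Z\le\sum_k\dim H_k-\sum_k\dim A(m^{(k)})+r=r+\sum_x\ell_x\Delta_{J_x}+\sum_k\gamma_k .
\]
By \eqref{gamma}, $\iota_Z\le\sum_x\ell_xc_x\le\ell^*c$.

(c) Put $f_i(m)=\tr(m_i^{(1)}\cdots m_i^{(\ell)})$, and let $I$ be the set of $i$ such that $f_i$ vanishes on $Z_1$. We claim that
\begin{equation}\label{sizeI}
|I|\le\min(2c,c+\delta).
\end{equation}
Let $\Sigma$ be the union of the sets $J_x$ and of the sets of simple reflections occurring in the minimal Weyl group elements which index the $X_a$. Then $|\Sigma|\le c$, so it suffices to show that $I\subseteq\Sigma\cup\Sigma^*$.

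Suppose that $i,i^*\notin\Sigma$. Every $m_i^{(k)}$ has rank one. Its image is the line fixed by $P(m^{(k)})$, and its kernel is the hyperplane fixed by $P'(m^{(k)})$. So $f_i(m)\ne0$ if and only if, for each $k$, the line given by the coordinate $b(k)$ is not in the hyperplane given by the coordinate $a(k)$. This is an open condition on $\cF$.

These lines and hyperplanes depend only on maximal parabolic subgroups of types $i$ and $i^*$, so they are constant on each translate $\prod_ag_aX_a$. Since $V_i$ is irreducible and $a(k)\neq b(k)$, the condition holds on a general translate. Hence it holds somewhere on $\Omega$, and $i\notin I$. This proves \eqref{sizeI}.

(d) Choose $m\in Z_1$ with $f_i(m)\ne0$ for all $i\notin I$, and write it as a limit of $t\cdot z$, where $t$ has valuation $a>0$, as in Lemma \ref{cone}. Over the algebraic closure of $\Bbbk((\tau))$, the semisimple part of $w(z)$ is conjugate to an element $g_0$ of the maximal torus such that $\mu=-\operatorname{val}(g_0)$ is dominant.

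The matrix $t^{\ell n_i}\rho_i(w(z))$ is integral, and its trace is a unit if $i\notin I$. Thus $\langle\omega_i,\mu\rangle\le\ell an_i$ for all $i$, with equality if $i\notin I$. By \eqref{gap}, the roots which are trivial on $g_0$ lie in the subsystem $\Phi_I$ generated by the $\alpha_i$, $i\in I$. The components of $\Phi_I$ have Coxeter numbers at most $h$, so $\iota_Z\le|\Phi_I|\le h|I|$. With \eqref{sizeI}, this is the second inequality.

Finally, apply \eqref{sizeI} to a component of a fiber of $\pi\circ w$. As $f_i(t\cdot z)=t^{\ell n_i}\tr\rho_i(w(z))$, in this case $|I|=r$. So all fibers of $\pi\circ w$ have codimension at least $r-\delta$, which gives $b\le c+\delta$.
\end{proof}

\section{Groups of bounded rank}

Let $G=\bG^F$, where $F$ is a Steinberg endomorphism, and write $|G|\asymp q^{\dim\bG}$ with the usual parameter $q$. (For Suzuki and Ree groups, $q^2$ is the order of the field.) In this section implied constants may depend on $\Phi$, $w$ and $s$, but not on $q$ or the characteristic.

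In a fixed affine embedding, $F$ can be given by polynomials of degree $O(q)$, and it has finitely many fixed points. So B\'ezout's theorem gives
\begin{equation}\label{bezout}
|X\cap G^d|=O(\deg X\cdot q^{\dim X})
\end{equation}
for every irreducible closed $X\subseteq\bG^d$. The closed sets used below are fibers of closed subschemes of fixed schemes of finite type over $\Z$. Hence the number and the degrees of their components are bounded.

\begin{propo}\label{bounded}
Let $\ell\ge2$ and $s>\beta:=\min(\ell+1,\beta(\Phi))$. Then $E_s(p_{w,G})=O(1)$.
\end{propo}

\begin{proof}
We may assume \eqref{dichotomy}.

(a) Suppose first that $w=x^{\pm\ell}$ or $\delta\le2$. Let $Z$ be as in Theorem \ref{geometry} and invariant under conjugation, and let $a$ be the codimension of $Y=\overline{w(Z)}$. We claim that
\begin{equation}\label{holder}
a\le\beta c .
\end{equation}
If $c=0$, this is Borel's theorem that $w$ is dominant \cite{Bo}, so let $c\ge1$. A general fiber of $\pi|_Y$ contains a conjugacy class of dimension $\dim\bG-r-\iota_Z$, whence $a\le b+\iota_Z$. We now apply Theorem \ref{geometry}.
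\begin{itemize}
\item If $\delta=0$, then $b\le c$ and $\iota_Z\le\min(\ell,h)c$.
\item If $w=x^{\pm\ell}$, the fibers of $\pi\circ w$ are finite unions of fibers of $\pi$, which have codimension $r$ \cite[\S6]{St}. So $b\le c$, and $\iota_Z\le\min(\ell,2h)c$.
\item Otherwise $b\le3c$ and $\iota_Z\le\min(\ell-2,2h)c$.
\end{itemize}
This proves \eqref{holder}.

For $t\ge0$, let $X_t\subseteq\bG^d$ be the closed set of points at which the fiber of $w$ has local dimension at least $(d-1)\dim\bG+t$. Let $Z$ be a component of $X_t$. It is invariant under conjugation, and a general fiber of $w|_Z$ has dimension at least $(d-1)\dim\bG+t$. Hence $t\le a-c\le(\beta-1)c$.

Let $\alpha_t$ be the proportion of $G^d$ lying in $X_t\setminus X_{t+1}$. When $\alpha_t\neq0$, let $\nu_t$ be the distribution of $w$ on that part of $G^d$. By \eqref{bezout},
\[
\alpha_t=O(q^{-t/(\beta-1)}),\qquad K(\nu_t)\le\|\nu_t\|_2^2\le\|\nu_t\|_\infty=O(q^t/\alpha_t).
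\]
As $s\ge\beta$, we get $\alpha_tK(\nu_t)^{1/s}=O(\alpha_t^{1-1/s}q^{t/s})=O(1)$. There are $O(1)$ values of $t$, so we are done.

(b) In the remaining case, $G$ is $\SL_n(q)$ or $\SU_n(q)$ with $n=h\ge3$, and $\ell^*\le\ell-2$. Put $\gamma=\min(\ell-2,2h)$. By Theorem \ref{geometry} and \eqref{bezout},
\[
\Pr[\iota(w)\ge j]=O(q^{-j/\gamma}).
\]
Let $\tilde G$ be $\GL_n(q)$ or $\GU_n(q)$, respectively. For $\tilde\chi\in\Irr(\tilde G)$ and $g\in G$ we have
\begin{equation}\label{green}
|\tilde\chi(g)|=O(q^{\iota(g)/2}).
\end{equation}
Indeed, $\tilde\chi$ is a combination of $O(1)$ Deligne--Lusztig characters with bounded coefficients \cite{LuSr}. By the character formula \cite[Theorem 4.2]{DL}, each of these is bounded at $g$ by $O(1)$ absolute values of Green functions of the centralizer of the semisimple part of $g$. That centralizer is a product of general linear and unitary groups. The Green functions of $\GL_m(q)$ at a unipotent element $u$ are polynomials in $q$ of degree at most $(\dim C(u)-m)/2$ \cite[III.7]{Mac}, and those of $\GU_m(q)$ are obtained by replacing $q$ with $-q$ \cite{Ka}. This proves \eqref{green}.

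The measure $p_{w,G}$ is a convex combination of the uniform measures $\nu_g$ on the classes $g^{\tilde G}\subseteq G$. If $\tilde\chi$ lies over $\chi\in\Irr(G)$, then
\[
|\hat\nu_g(\chi)|=|\tilde\chi(g)|/\tilde\chi(1)=O(q^{\iota(g)/2}/\chi(1)).
\]
Since $\gamma(1+1/h)\le\gamma+2<s$, we can choose $t\in(2/h,1]$ with $\gamma(1+t/2)\le s$. Then
\[
K(\nu_g)\le\sum_\chi\chi(1)^2|\hat\nu_g(\chi)|^{2+t}=O\bigl(q^{\iota(g)(1+t/2)}\zeta_G(t)\bigr)=O(q^{s\iota(g)/\gamma}).
\]
Summing over the $O(1)$ values of $\iota(g)$ completes the proof.
\end{proof}

\section{Classical groups of large rank}

Until Proposition \ref{tail} we assume that $w=y_\ell\cdots y_1$ is not a proper power and that $\ell^*\le\ell-2$.

A \emph{sheaf} $X$ over a field $\F$ consists of finite-dimensional spaces $X_0$ and $X_x$, one for each generator $x$, with linear maps $\partial_0,\partial_1\colon X_x\to X_0$. Sheaves form an abelian category, on which
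\[
\eu(X)=\dim X_0-\sum_x\dim X_x
\]
is additive. We call $X$ \emph{injective} if all the maps $\partial_0,\partial_1$ are injective. In that case each $x$ acts on $X_0$ as the partially defined injection $\partial_1\partial_0^{-1}$. A representation $V$ of $F_d$ is an injective sheaf, with $V_0=V_x=V$, $\partial_0=1$ and $\partial_1=x$.

Three small sheaves will be used; in each, the spaces not mentioned are zero. A \emph{point} has $X_0=\F$. An \emph{$x$-edge} has $X_x=\F$. A \emph{hair} has $X_0=X_x=\F$ for some $x$, with exactly one of $\partial_0,\partial_1$ non-zero.

By a \emph{module} we mean a finite-dimensional $\F[T^{\pm1}]$-module. We write $\hom$ for the dimension of a space of morphisms. If $m_{\lambda,i}(M)$ is the number of Jordan blocks of $M$ with eigenvalue $\lambda$ and size at least $i$, then
\[
\hom(M,M')=\sum_{\lambda,i}m_{\lambda,i}(M)m_{\lambda,i}(M').
\]
So $\hom$ is symmetric on modules, satisfies the Cauchy--Schwarz inequality, and does not increase on passing to subquotients.

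For a module $M$, define a sheaf $\cN(M)$ as follows. Take a cycle with vertices $j\in\Z/\ell\Z$, whose $j$th edge $(1\le j\le\ell)$ joins $j-1$ to $j$. Put a copy of $M$ on each vertex and each edge. The space $\cN(M)_0$ is the sum of the vertex copies $M[j]$, and $\cN(M)_x$ is the sum of the copies on the edges with $y_j=x^{\pm1}$. The $j$th edge copy maps identically to $M[j-1]$ and to $M[j]$, except that the last edge maps to $M[0]$ by $T$. These two maps are $\partial_0,\partial_1$ if $y_j=x$, and $\partial_1,\partial_0$ if $y_j=x^{-1}$. Note that $\eu(\cN(M))=0$.

For injective $Y$, let $Z(Y)$ be the largest subspace of $Y_0$ on which $w$ is defined and which $w$ maps onto itself. It is a module, with $T$ acting as $w$. Restriction to $M[0]$ identifies morphisms $\cN(M)\to Y$ with module maps $M\to Z(Y)$.

\begin{lem}\label{stack}
\begin{enumerate}[\rm(i)]
\item Every subsheaf $R\subseteq\cN(M)$ has $\eu(R)\ge0$, with equality only if $R=\cN(M')$ for a submodule $M'$.
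\item If $Y$ is an injective quotient of $\cN(M)$, then
\[
\dim Z(Y)\le\dim Y_0/\ell-\eu(Y).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The cyclic conjugates $w_j=(y_j\cdots y_1)w(y_j\cdots y_1)^{-1}$ are distinct. Use them to order the vertices by means of a bi-invariant total order on $F_d$. If an edge labelled $x$ maps to the vertices $i$ and $i'$ under $\partial_0$ and $\partial_1$, then $w_{i'}=xw_ix^{-1}$. So the edges labelled $x$ can be ordered in such a way that both $\partial_0$ and $\partial_1$ are strictly increasing. This is a stacking in the sense of \cite{LW}.

Let $U_j,U_j'\subseteq M$ be the spaces of leading coefficients of $R$ at the $j$th vertex and the $j$th edge. Then $U_j'\subseteq U_{j-1}$ and $U_j'\subseteq U_j$, the latter being replaced by $TU'_\ell\subseteq U_0$ for $j=\ell$. With $u_j=\dim U_j$, we obtain
\begin{equation}\label{variation}
\eu(R)=\sum_j(u_j-\dim U_j')\ge\sum_j\max(0,u_j-u_{j-1})\ge\max_ju_j-\min_ju_j .
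\end{equation}
At the smallest vertex $j_0$ we have $U_{j_0}=R_0\cap M[j_0]$.

If $\eu(R)=0$, then all $U_j$ and $U_j'$ are equal to one submodule $M'$. The sheaf $R\cap\cN(M')$ and the image of $R$ in $\cN(M/M')$ both have $\eu\ge0$, so both have $\eu=0$. The former contains $M'[j_0]$, so it equals $\cN(M')$ by \eqref{variation}. Comparing dimensions proves (i).

For (ii), the map $\cN(Z(Y))\to Y$ is surjective, and it is injective on each vertex copy. Its kernel $R$ therefore has $u_{j_0}=0$, and \eqref{variation} gives
\[
\ell\dim Z(Y)-\dim Y_0=\dim R_0\le\ell\eu(R)=-\ell\eu(Y).\qedhere
\]
\end{proof}

For sheaves $X,Y$, let $\eta(X,Y)$ be the dimension of the kernel of
\[
\partial_0\otimes\partial_0-\partial_1\otimes\partial_1\colon\bigoplus_xX_x\otimes Y_x\to X_0\otimes Y_0 .
\]
It is symmetric, and subadditive on short exact sequences. Call a pairing $B$ of $X_0$ with $Y_0$ \emph{invariant} if it vanishes on the image of this map. The invariant pairings form a space of dimension
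\begin{equation}\label{pairings}
\dim X_0\dim Y_0-\sum_x\dim X_x\dim Y_x+\eta(X,Y).
\end{equation}

Suppose that $Y$ is injective. Then $\eta(X,Y)$ is $0$ if $X$ is a point or a hair, and is $\dim Y_x$ if $X$ is an $x$-edge. Moreover $\eta(\cN(M),Y)=\hom(M^*,Z(Y))$. Indeed, after changing the sign on the edges with $y_j=x^{-1}$, an element of the kernel is the same thing as a morphism $\cN(M^*)\to Y$.

Now fix a direct sum $M=\bigoplus_aM^a$ of cyclic modules, of dimensions $k_a$, and put $k=\dim M$. Write $M^{<b}=\bigoplus_{a<b}M^a$ and $k_{<b}=\dim M^{<b}$. A \emph{shape} for $M$ is an injective quotient $S=\cN(M)/R$ in which $M[0]$ embeds. Let $S^{<b}\subseteq S$ be the image of $\cN(M^{<b})$, and write
\[
S^b=S^{<b+1}/S^{<b}=\cN(M^b)/R^b,\qquad c_b=\eu(R^b)\ge0 .
\]
Put
\[
c=\sum_bc_b=-\eu(S),\qquad z=\dim Z(S)-k,\qquad \omega(S)=\sum_b\hom(R^b,S^{<b}).
\]
Since $\dim S_0=\ell k-\dim R_0$, Lemma \ref{stack}(ii) gives
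\begin{equation}\label{extra}
z+\dim R_0/\ell\le c .
\end{equation}

If $c_a=0$, then $S^a$ is $\cN$ of a quotient of $M^a$, by Lemma \ref{stack}(i). In this case put $P_{a,x}=0$ for all $x$.

Suppose that $c_a\ge1$. Start from a generator of $M^a[0]$ and go $k_a$ times around the cycle. This filters $\cN(M^a)$ with factors one point, $\ell k_a-1$ hairs and one edge. The induced filtration of $S^a$ has as its non-zero factors at most one point, some hairs and some edges. Let $P_{a,x}$ be the number of $x$-edges among them. Computing $\eu(S^a)$ shows that there are at most $c_a+1$ edges. So in both cases
\begin{equation}\label{edges}
\sum_xP_{a,x}\le2c_a .
\end{equation}

\begin{lem}\label{homs}
For every shape $S$, every $b$ and every injective sheaf $Y$,
\begin{align}
\eta(S^{<b},Y)&\le\sum_{a<b}\sum_xP_{a,x}\dim Y_x+\hom((M^{<b})^*,Z(Y)),\label{etabound}\\
\hom(R^b,S^{<b})&\le\ell c_bk_{<b}+\sum_{a<b}\sum_xP_{a,x}\dim R_x^b+k\dim R_0^b/\ell .\label{hombound}
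\end{align}
\end{lem}

\begin{proof}
The first inequality follows from the filtrations just described. For the second, we may assume that $\F$ is algebraically closed.

Call a sheaf $L\ne0$ \emph{stable} if $\eu(L)=0$ and all its non-zero proper subsheaves have $\eu>0$. Hairs are stable, and so is $\cN(A)$ when $\dim A=1$, by Lemma \ref{stack}(i). By considering $\eu$ of the image, we see that a non-zero morphism between stable sheaves is an isomorphism, and that a stable sheaf has no non-zero morphism to a point. In particular $\hom(L,L)=1$ for stable $L$.

Let $X\neq0$ be a sheaf all of whose subsheaves have $\eu\ge0$. If some non-zero subsheaf has $\eu=0$, a minimal one is stable, and we factor it out. Otherwise we factor out a point. In either case all subsheaves of the quotient have $\eu\ge0$. Hence $R^b$ has a filtration whose factors are $c_b$ points and some stable sheaves $L$.

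Each point contributes $\dim S_0^{<b}\le\ell k_{<b}$ to the bound. If $L$ is a hair, it contributes $0$, because $S^{<b}$ is injective. For any other $L$, filter $S^{<b}$ by points, hairs, the edges counted above, and at most $k$ sheaves $\cN(A)$ with $\dim A=1$. Points and hairs contribute $0$, and an $x$-edge contributes $\dim L_x$. A factor $\cN(A)$ contributes at most $1$, and contributes only if $\dim L_0=\ell$. Summing over $L$ gives \eqref{hombound}.
\end{proof}

\begin{lem}\label{budget}
Let $S$ be a shape for $M$.
\begin{enumerate}[\rm(i)]
\item If $S'$ is a shape for $M^*$ and $c'=-\eu(S')$, then
\[
\omega(S)+\omega(S')+\eta(S,S')\le\hom(M,M)+(2\ell-1)k(c+c').
\]
\item If a bar denotes twisting by an automorphism of $\F$ of order at most $2$, then
\[
\omega(S)+\sum_b\eta(S^b,\overline{S^{<b}})\le\tfrac12\hom(M,M)+(2\ell-1)kc .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $e=\max_x\dim S_x$, and use primes for the data of $S'$. By \eqref{etabound} and \eqref{edges},
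\[
\eta(S,S')\le2ce'+\hom(M^*,Z(S'))\le2ce'+\hom(M,M)+kz'.
\]
The same holds with $S$ and $S'$ interchanged, and $\min(2ce',2c'e)\le ce+c'e'$. So it suffices to prove that $\omega(S)+ce+kz\le(2\ell-1)kc$.

Put $r_{a,x}=\sum_{b>a}\dim R_x^b$. By \eqref{hombound}, \eqref{edges} and \eqref{extra},
\[
\omega(S)+ce+kz\le\sum_ac_a\bigl(\ell k_{<a}+2\max_xr_{a,x}+e\bigr)+kc .
\]
Choose $y$ with $e=\dim S_y=\ell_yk-\dim R_y$. We have $r_{a,x}\le\ell_x(k-k_{<a})$ and $r_{a,x}\le\dim R_x$. If $x=y$, these give
\[
\ell k_{<a}+2r_{a,x}+e\le\ell k+\ell_yk .
\]
If $x\ne y$, the left side is at most $(\max(\ell,2\ell_x)+\ell_y)k$, and $\ell_x+\ell_y\le\ell$. In both cases it is at most $(\ell+\ell^*)k\le(2\ell-2)k$, as required.

(ii) A non-zero vector in the kernel of $\partial_0$ or $\partial_1$ generates a hair or an edge. Factoring out such subsheaves of $S^b$ repeatedly, we reach an injective quotient $Y$, possibly zero. If $j$ edges were removed, then $\eu(Y)=j-c_b$. By Lemma \ref{stack}(ii), the image of $M^b$ has codimension at most $c_b-j$ in $Z(Y)$. Using \eqref{etabound} for the twisted shape, we get
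\begin{align*}
\eta(S^b,\overline{S^{<b}})&\le j\ell^*k_{<b}+\eta(Y,\overline{S^{<b}})\\
&\le j\ell^*k_{<b}+\sum_{a<b}\sum_xP_{a,x}\dim S_x^b+\hom(\overline{M^{<b}}^{\,*},M^b)+(c_b-j)k_{<b}.
\end{align*}
Add \eqref{hombound}, note that $\dim R_x^b+\dim S_x^b=\ell_xk_b$, and sum over $b$. By \eqref{edges} and \eqref{extra}, the left side of (ii) is at most
\[
\sum_{a<b}\bigl((\ell+\ell^*)c_bk_a+2\ell^*c_ak_b\bigr)+kc+\sum_{a<b}\hom(\overline{M^a}^{\,*},M^b).
\]
The first sum is at most $(\ell+\ell^*)kc$. The terms of the last sum are symmetric in $a$ and $b$, so it is at most $\frac12\hom(\overline M^*,M)\le\frac12\hom(M,M)$.
\end{proof}

Let $\tilde G$ be one of $\GL_n(q)$, $\GU_n(q)$, $\Sp_n(q)$, $\mathrm O_n^\pm(q)$, where $n$ is even in the last case if $q$ is even. Let $V=\F^n$ be the natural module, so that $|\F|=q^2$ in the unitary case and $|\F|=q$ otherwise. Put $Q=q$ in the linear and unitary cases, and $Q=q^{1/2}$ in the others.

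For $g\in\tilde G$, let $D(g)$ be the dimension of the commutant of $g$ in $\mathrm{End}_\F(V)$. The known formulas for centralizers \cite{Wa}, \cite[Chapters 3--7]{LiSe} give, with an absolute implied constant,
\begin{equation}\label{centralizer}
|C_{\tilde G}(g)|=Q^{D(g)+O(n)} .
\end{equation}
Also, $\tilde G$ has $Q^{O(n)}$ conjugacy classes \cite{FG}. We now allow $w$ to be any non-trivial cyclically reduced word.

\begin{propo}\label{tail}
Let $\e>0$, and let $n$ be sufficiently large in terms of $\ell$ and $\e$. Then, for all $q$ and $D$, and for $g$ uniform in $\tilde G^d$,
\[
\Pr[D(w(g))\ge D]\le Q^{-D/\ell+\e n^2}.
\]
\end{propo}

\begin{proof}
(a) Write $w=u^m$, where $u$ is not a proper power. Let $A$ denote conjugation by $u(g)$ on $\mathrm{End}(V)$. Over the algebraic closure, $A^m-1$ is a product of $m$ operators $A-\zeta$. Each of these has kernel of dimension at most $D(u(g))$, by Cauchy--Schwarz. Hence $D(w(g))\le mD(u(g))$, and it suffices to treat $u$.

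If some generator occurs only once in $u$, then $u(g)$ is uniform and the result follows from \eqref{centralizer}. So we may assume that $w$ satisfies the hypotheses made at the start of the section.

(b) Let $T$ act on $V$ as $w(g)$. Fix an $n$-dimensional module $W$, and put $D=\hom(W,W)$. There are at most $|\F|^n$ choices of $W$, so it suffices to bound $\Pr[V\cong W]$.

Fix a large integer $k_0$, and put $\theta=1/(2\ell-1)$. Below, implied constants depend only on $\ell$ and $k_0$. Form a direct summand $M$ of $W$ as follows. For each indecomposable module of dimension at most $k_0$ which occurs in $W$ with multiplicity $m$, take $\lfloor\theta m\rfloor$ copies. Then
\begin{equation}\label{choice}
k\le\theta n,\qquad\hom(M,M)\le\theta^2D,\qquad\hom(M,W)\ge\theta D-n^2/k_0-k_0n .
\end{equation}
For the last inequality, note that $W$ has at most $n/k_0$ larger indecomposable summands, each contributing at most $n$. Rounding costs at most $k_0$ times the dimension of each primary component.

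Let $\xi$ be the number of injective module maps $M\to V$. In the linear case, multiply this by the number of injective maps $M^*\to V^*$. At least a proportion $2^{-n}$ of the endomorphisms of $W$ are invertible, and $M$ is a summand of $W$. So
\[
\xi\ge Q^{2\hom(M,W)-O(n)}\quad\text{whenever }V\cong W.
\]
We will show that
\begin{equation}\label{moment}
\mathbf E\,\xi\le Q^{\hom(M,M)+O(n)} .
\end{equation}
Granting this, Markov's inequality and \eqref{choice} give
\[
\Pr[V\cong W]\le Q^{-(2\theta-\theta^2)D+2n^2/k_0+O(n)} .
\]
As $2\theta-\theta^2=(4\ell-3)/(2\ell-1)^2\ge1/\ell$, the proposition follows on taking $k_0$ large.

(c) An injective map $M\to V$ amounts to a shape $S$ together with an embedding of sheaves $S\to V$. Given $R\cap\cN(M^{<b})$ and $R^b$, the choices for $R\cap\cN(M^{<b+1})$ correspond to the morphisms $R^b\to S^{<b}$. Each $\cN(M^b)$ has $Q^{O(1)}$ subsheaves. Therefore
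\begin{equation}\label{shapes}
\sum_S|\F|^{-\omega(S)}\le Q^{O(n)} .
\end{equation}
Write $v=\dim S_0$ and $e_x=\dim S_x$. By \eqref{choice}, $v\le n$ and $n-2e_x\ge n/\ell$.

Suppose first that $V$ carries a form; in the orthogonal case we use the polar form. An embedding $S\to V$ induces an invariant form $B$ on $S_0$. Given $B$ on $S_0^{<b}$, two extensions to $S_0^{<b+1}$ differ by an invariant pairing of $S^b$ with $\overline{S^{<b}}$, together with $O(1)$ further coordinates. Here the bar is trivial unless $\tilde G$ is unitary. By \eqref{pairings}, the number of possible $B$ is at most
\[
|\F|^{\frac12v^2-\frac12\sum_xe_x^2+\sum_b\eta(S^b,\overline{S^{<b}})+O(n)} .
\]
Choosing the images of basis vectors in turn shows that at most $|\F|^{nv-v^2/2+O(n)}$ linear embeddings $S_0\to V$ induce a given $B$.

Such an embedding is a morphism of sheaves if and only if each $g_x$ maps one prescribed independent $e_x$-tuple to another. By Witt's theorem, this has probability at most the reciprocal of the number of independent $e_x$-tuples isometric to the first. That number is at least $|\F|^{ne_x-e_x^2/2-O(n)}$. Indeed, after $i$ vectors have been chosen, the next lies in an affine subspace of dimension $n-i$, on whose direction the form has rank at least $n/\ell$. Prescribing the value of the quadratic or Hermitian form retains at least a proportion $1/(2q)$ of this subspace, and only $|\F|^i$ vectors violate independence.

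Multiplying these bounds, we obtain
\[
\mathbf E\,\xi\le Q^{O(n)}\sum_S|\F|^{-nc+\sum_b\eta(S^b,\overline{S^{<b}})} .
\]
Since $n\ge(2\ell-1)k$ and $|\F|=Q^2$, Lemma \ref{budget}(ii) and \eqref{shapes} give \eqref{moment}.

In the linear case we have two shapes $S\subseteq V$ and $S'\subseteq V^*$, with an invariant pairing between them. By \eqref{pairings} there are $q^{vv'-\sum_xe_xe_x'+\eta(S,S')}$ such pairings. Each is induced by at most $q^{nv+nv'-vv'}$ pairs of linear embeddings.

The group $\GL(V)$ is transitive on pairs consisting of an independent $e_x$-tuple in $V$ and an independent $e_x'$-tuple in $V^*$ with prescribed pairing. As $e_x+e_x'\le n$, there are at least $q^{ne_x+ne_x'-e_xe_x'-O(n)}$ such pairs. Hence
\[
\mathbf E\,\xi\le q^{O(n)}\sum_{S,S'}q^{-n(c+c')+\eta(S,S')},
\]
and \eqref{moment} follows from Lemma \ref{budget}(i) and \eqref{shapes}.
\end{proof}

\begin{propo}\label{large}
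Let $s>\ell$. If $n$ is sufficiently large in terms of $\ell$ and $s$, and $G$ is $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$ or $\Omega_n^\pm(q)$, then $E_s(p_{w,G})\le3$.
\end{propo}

\begin{proof}
Decompose $p_{w,G}$ into the uniform measures $\nu_g$ on conjugacy classes, for which
\[
K(\nu_g)=\sum_\chi|\chi(g)|^3/\chi(1)\le|C_G(g)| .
\]
By \cite[Theorem 1.3]{GLT}, there is an absolute constant $\delta_0>0$ such that $|C_G(g)|\le|G|^{\delta_0}$ implies $|\chi(g)|\le\chi(1)^{1/6}$ for all $\chi\in\Irr(G)$. For such $g$ we have $K(\nu_g)\le\zeta_G(1/2)\le2$ if $n$ is large.

By \eqref{centralizer}, all other $g$ have $D(g)\ge\delta_1n^2$, with $\delta_1>0$ absolute. Since $[\tilde G:G]\le q+3$, Proposition \ref{tail} bounds their contribution by
\[
(q+3)^d\sum_{\delta_1n^2\le D\le n^2}Q^{D/s-D/\ell+\e n^2+O(n)} .
\]
This is at most $1$ if $\e<\delta_1(1/\ell-1/s)$ and $n$ is large.
\end{proof}

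\section{Alternating groups}

Fix $0<\e<1$ and an integer $L\ge12/\e$. For $g\in\SSS_n$, let $m(g)$ be the number of cycles of $g$ of length at most $L$. In this section $C\ge1$ denotes constants depending only on $\ell$, $\e$ and $L$, and $0^0=1$.

\begin{lem}\label{cycles}
For $g$ uniform in $\AAA_n^d$ and $m\ge1$,
\[
\Pr[m(w(g))\ge m]\le C(C/m)^{(1-\e)m/\ell}.
\]
\end{lem}

\begin{proof}
At the cost of a factor $2^d$ we may work in $\SSS_n^d$, and we may assume that $n$ and $m$ are large. Consider the graph with an edge from $i$ to $g_x(i)$ for each point $i$ and each generator $x$.

Every cycle of $w(g)$ of length at most $L$ traces a closed non-backtracking walk of length at most $L\ell$, and this walk contains an embedded circuit. Choose such a circuit for each of $m$ cycles. An edge lies on at most $\ell$ of the walks, since the edge and a position in $w$ determine the cycle.

Fix a set $B$ of $\lfloor\e n/(2L\ell)\rfloor$ points. If $g$ is conjugated by a random permutation, each circuit meets $B$ with probability at most $\e/2$. So with probability at least $1/2$, at least $(1-\e)m$ of the circuits avoid $B$.

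Now reveal the values $g_x(i)$, $i\notin B$, in a fixed order. Call a step \emph{closing} if its edge completes an embedded circuit of length at most $L\ell$. On the event above, there are at least $j=\lceil(1-\e)m/\ell\rceil$ closing steps.

At a closing step, $g_x(i)$ is joined to $i$ by a path of length less than $L\ell$ which has already been revealed. This leaves at most $C$ values out of at least $|B|$ available ones. Given the past, a step is therefore closing with probability at most $C/n$. So the probability in the lemma is at most $C\binom{dn}{j}(C/n)^j\le C(edC/j)^j$.
\end{proof}

\begin{lem}\label{symchar}
If $g\in\SSS_n$, $m=m(g)$ and $\chi\in\Irr(\SSS_n)$, then
\[
|\chi(g)|\le C(Cm)^{m/2}\chi(1)^{2/L}.
\]
\end{lem}

\begin{proof}
Put $u=1+\log\chi(1)$. A subdiagram of the Young diagram of $\chi$ with $t$ corners contains the staircase $(t,t-1,\ldots,1)$. Filling its antidiagonals in turn shows that $\chi(1)\ge1!\,2!\cdots t!\ge2^{t(t-1)/2}$, so $t\le C\sqrt u$. The subdiagram has at most $Lt$ removable rim hooks of any given length at most $L$, since each contains a corner.

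Apply the Murnaghan--Nakayama rule to the $m$ short cycles. This writes $\chi(g)$ as a sum of at most $(Cu)^{m/2}$ terms $\pm\psi(g')$, where $\psi(1)\le\chi(1)$ and all cycles of $g'$ are longer than $L$. By \cite[Theorem 1.2]{LS1}, we have $|\psi(g')|\le\psi(1)^{1/(L+1)+o(1)}$ as the degree of $g'$ grows. Thus $|\psi(g')|\le C\chi(1)^{1/L}$ in all cases. Finally, $u^{m/2}\le(Lm)^{m/2}e^{u/L}$.
\end{proof}

\begin{propo}\label{alt}
For $s>\ell$, the quantity $E_s(p_{w,\AAA_n})$ is bounded independently of $n$.
\end{propo}

\begin{proof}
Choose $\e$ with $(1+\e)/s<(1-\e)/\ell$. The measure $p_{w,\AAA_n}$ is a convex combination of the uniform measures $\nu_g$ on the classes $g^{\SSS_n}\subseteq\AAA_n$. With $m=m(g)$, Lemma \ref{symchar} gives
\[
K(\nu_g)\le\sum_{\chi\in\Irr(\SSS_n)}\chi(1)^{-\e}|\chi(g)|^{2+\e}\le C(Cm)^{(1+\e)m}\zeta_{\SSS_n}(\e/2).
\]
By Lemma \ref{cycles}, $E_s(p_{w,\AAA_n})$ is therefore bounded by the convergent series
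\[
C+C\sum_{m\ge1}(Cm)^{(1+\e)m/s}(C/m)^{(1-\e)m/\ell}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
Up to renaming variables there are finitely many words to consider. With finitely many exceptions, a finite simple group is alternating or is a quotient of a group covered by Proposition \ref{large} or Proposition \ref{bounded}, the latter being needed for finitely many root systems only. Together with Proposition \ref{alt}, this proves the theorem.
\end{proof}

\section{The $L^p$ Waring problem}

Let $p'$ be the exponent conjugate to $p$. For an invariant function $f$ on $G$ we have
\[
\|f\|_2^2=\sum_\chi\chi(1)^2|\hat f(\chi)|^2,\qquad\|f\|_\infty\le\sum_\chi\chi(1)^2|\hat f(\chi)| .
\]
Interpolation gives the Hausdorff--Young inequality $\|f\|_p^{p'}\le\sum_\chi\chi(1)^2|\hat f(\chi)|^{p'}$ for $p\ge2$. Convolution corresponds to multiplying the coefficients $\hat f(\chi)$.

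\begin{lem}\label{convolution}
Let $s\ge3$, and let $\mu,\mu_1,\ldots,\mu_N$ be invariant probability measures on $G$.
\begin{enumerate}[\rm(i)]
\item $\sum_\chi\chi(1)^2|\hat\mu(\chi)|^s\le E_s(\mu)^s$.
\item If $N\ge2$ and $Np'\ge s$, then $\|\mu_1*\cdots*\mu_N\|_p\le\prod_iE_s(\mu_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is Minkowski's inequality, since $|\hat\nu(\chi)|\le1$ for a probability measure $\nu$. For (ii), by the triangle inequality it suffices to show that
\[
\|\nu_1*\cdots*\nu_N\|_p\le\prod_iK(\nu_i)^{1/(Np')}
\]
for invariant probability measures $\nu_i$. For $p\ge2$, this follows from the Hausdorff--Young and H\"older inequalities, as $Np'\ge3$. For $p<2$, use $\|f\|_p\le\|f\|_1^{1-2/p'}\|f\|_2^{2/p'}$ and the case $p=2$, which is valid because $2N\ge3$.
\end{proof}

By (i), $|\hat\mu(\chi)|\le E_s(\mu)\chi(1)^{-2/s}$. The least degree of a non-trivial character of a finite simple group tends to infinity with the order of the group. So if $E_s(p_{w,G})$ is bounded on a family of simple groups, with $s\ge3$, then for every $s'>s$
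\begin{equation}\label{fourier}
\sum_{\chi\ne1_G}\chi(1)^2|\hat p_{w,G}(\chi)|^{s'}\to0\quad\text{as }|G|\to\infty .
\end{equation}

The next lemma supplies the lower bounds.

\begin{lem}\label{sharp}
Let $G$ range over an infinite family of simple groups of fixed Lie type, with rank $r$ and Coxeter number $h$. Suppose that $\mu=p_{x^m,G}$ satisfies $\mu(1)\ge c_0q^{-r}$, with $m$ and $c_0>0$ fixed. If $N\le(h+1)(1-1/p)$ and $(h,N)\ne(2,3)$, then $x_1^m\cdots x_N^m$ is not almost uniform in $L^p$ on this family.
\end{lem}

\begin{proof}
We have $|G|\asymp q^{r(h+1)}$ and
\[
\|\mu^{*N}-U_G\|_p\ge|G|^{1-1/p}\mu(1)^N-|G|^{-1/p}.
\]
This stays away from $0$ for large $G$, unless $p=\infty$ and $N=h+1$.

In that case $N\ge4$. Let $\nu$ be the restriction of $\mu$ to the regular semisimple elements. Its mass tends to $1$, by \eqref{bezout}. Irreducible characters are bounded on these elements in terms of $r$ (see \cite[\S4]{LST}), so
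\[
|G|\nu^{*N}(1)=\sum_\chi\chi(1)^2\hat\nu(\chi)^N=1+o(1)+O(\zeta_G(2)-1)\to1 .
\]
Now $\mu^{*N}(1)\ge\nu^{*N}(1)+\mu(1)^N$, and $|G|\mu(1)^N$ is bounded away from $0$.
\end{proof}

The excluded case $(h,N)=(2,3)$ forces $p=\infty$, and it is settled by $x_1^2x_2^2x_3^2$, as noted in \cite[\S1]{LST}. For instance, all Frobenius--Schur indicators of $G=\SL_2(2^f)$ equal $1$. So $|G|$ times the probability that this word is trivial equals $\zeta_G(1)$, which tends to $2$.

\begin{proof}[Proof of Theorems \ref{main} and \ref{coxeter}]
We begin with sufficiency. Let $w=w_1\cdots w_N$, so that $p_{w,G}$ is the convolution of the $p_{w_i,G}$. Put $\beta=\ell+1$ for Theorem \ref{main}, and $\beta=\beta(\Phi)$ for Theorem \ref{coxeter}. Then $\beta\ge3$, and $E_s(p_{w_i,G})$ is bounded for every $s>\beta$, by Theorem \ref{energy} or Proposition \ref{bounded}. Assume that $N\ge2$ and $N>\beta(1-1/p)$.

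If $p=\infty$, then $N>\beta$, and \eqref{fourier} gives
\[
\|p_{w,G}-U_G\|_\infty\le\prod_{i=1}^N\Bigl(\sum_{\chi\ne1_G}\chi(1)^2|\hat p_{w_i,G}(\chi)|^N\Bigr)^{1/N}\to0 .
\]
If $p<\infty$, choose a finite $p_1>p$ with $Np_1'>\beta$. By Lemma \ref{convolution}(ii), $\|p_{w,G}-U_G\|_{p_1}$ is bounded. By \cite[Theorem 1]{LST}, $\|p_{w,G}-U_G\|_1\to0$. H\"older's inequality now gives convergence in $L^p$. This proves Theorem \ref{coxeter}(i) and the implication (iii)$\Rightarrow$(i) of Theorem \ref{main}.

For Theorem \ref{coxeter}(ii), fix the characteristic, and let $m$ be the order of a regular unipotent element. Its centralizer has order $O(q^r)$, so Lemma \ref{sharp} and the remark after it apply.

In Theorem \ref{main}, the implication (i)$\Rightarrow$(ii) is trivial. Suppose that (iii) fails. If $N=1$, take $G=\PSL_2(q)$ with $q\equiv1\pmod{2\ell}$. About half of $G$ consists of elements whose centralizer is a cyclic group of order $(q-1)/2$, and only about $1/\ell$ of these are $\ell$th powers. So $x^\ell$ is not almost uniform even in $L^1$.

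Otherwise $N\le(\ell+1)(1-1/p)$. Take $G=\PSL_\ell(q)$, for which $h=\ell$. The companion matrix of $T^\ell+(-1)^\ell$ lies in $\SL_\ell(q)$, has scalar $\ell$th power, and has a centralizer of order $O(q^{\ell-1})$. So Lemma \ref{sharp} with $m=\ell$, and the remark after it, show that (ii) fails.
\end{proof}

\section{Some applications}

Our first application makes explicit the exponent in the Fourier bound conjectured at the end of \cite[\S4]{LST}. The existence of some positive exponent is known; see \cite[\S3.3]{BG}.

\begin{corol}
Let $w$ be a non-trivial word of length $\ell\ge2$, and let $\e<2/(\ell+1)$. For all sufficiently large finite simple groups $G$ and all $\chi\in\Irr(G)$,
\[
\Bigl|\sum_{g\in G}p_{w,G}(g)\chi(g)\Bigr|\le\chi(1)^{1-\e}.
\]
\end{corol}

\begin{proof}
We may assume that $\e>0$ and $\chi\neq1_G$. Apply \eqref{fourier} with $s'=2/\e$.
\end{proof}

The next result allows words of different lengths. It also shows that parts (i)--(iii) of \cite[Theorem 5]{LST} hold with $\ell+2$ factors in place of $2\cdot10^{18}\ell^4$.

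\begin{corol}
Let $w=w_1\cdots w_N\in F_d$ be a product of pairwise disjoint non-trivial words of lengths $\ell_i$, where
\[
\sum_{i=1}^N\frac1{\ell_i+1}>1 .
\]
Then $w$ is almost uniform in $L^\infty$ on finite simple groups. Moreover, for every semisimple algebraic group $\bG$ over any field, the morphism $w\colon\bG^d\to\bG$ is flat, and
\[
\dim\mathrm{Hom}(\langle x_1,\ldots,x_d\mid w\rangle,\bG)=(d-1)\dim\bG .
\]
\end{corol}

\begin{proof}
If some $\ell_i=1$, then $p_{w,G}=U_G$. Otherwise choose $s_i>\ell_i+1$ with $\sum_i1/s_i=1$, and apply H\"older's inequality and \eqref{fourier}. By \cite[Proposition 2.5]{LST}, almost uniformity in $L^\infty$ on the finite simple groups of Lie type implies flatness. The dimension formula follows, because the representation variety is the fiber of $w$ over the identity.
\end{proof}

\begin{thebibliography}{AGKL}

\bibitem[AGKL]{AGKL} N. Avni, I. Glazer, P. Keevash and N. Lifshitz, Character estimates in compact Lie groups and $L^q$-mixing of word measures, arXiv:2612.09211.

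\bibitem[Bo]{Bo} A. Borel, On free subgroups of semi-simple groups, \emph{Enseign. Math.} \textbf{29} (1983), 151--164.

\bibitem[BG]{BG} E. Breuillard and I. Glazer, Word maps and random words, arXiv:2502.00417.

\bibitem[DL]{DL} P. Deligne and G. Lusztig, Representations of reductive groups over finite fields, \emph{Ann. of Math.} \textbf{103} (1976), 103--161.

\bibitem[EJ]{EJ} S. Eberhard and U. Jezernik, Babai's conjecture for high-rank classical groups with random generators, \emph{Invent. Math.} \textbf{227} (2022), 149--210.

\bibitem[EPS]{EPS} D. Ernst-West, D. Puder and M. Seidel, Word measures on $\GL_N(q)$ and free group algebras, arXiv:2110.11099.

\bibitem[Fr]{Fr} J. Friedman, Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture, \emph{Mem. Amer. Math. Soc.} \textbf{233} (2015), no. 1100.

\bibitem[FG]{FG} J. Fulman and R. Guralnick, Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements, \emph{Trans. Amer. Math. Soc.} \textbf{364} (2012), 3023--3070.

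\bibitem[GLT]{GLT} R. Guralnick, M. Larsen and P. H. Tiep, Character levels and character bounds. II, arXiv:1904.08070.

\bibitem[Ka]{Ka} N. Kawanaka, Generalized Gelfand--Graev representations and Ennola duality, \emph{Adv. Stud. Pure Math.} \textbf{6} (1985), 175--206.

\bibitem[Kl]{Kl} S. Kleiman, The transversality of a general translate, \emph{Compositio Math.} \textbf{28} (1974), 287--297.

\bibitem[LS1]{LS1} M. Larsen and A. Shalev, Characters of symmetric groups: sharp bounds and applications, \emph{Invent. Math.} \textbf{174} (2008), 645--687.

\bibitem[LS2]{LS2} M. Larsen and A. Shalev, Fibers of word maps and some applications, \emph{J. Algebra} \textbf{354} (2012), 36--48.

\bibitem[LST]{LST} M. Larsen, A. Shalev and P. H. Tiep, Probabilistic Waring problems for finite simple groups, \emph{Ann. of Math.} \textbf{190} (2019), 561--608.

\bibitem[La]{La} R. Lawther, Elements of specified order in simple algebraic groups, \emph{Trans. Amer. Math. Soc.} \textbf{357} (2005), 221--245.

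\bibitem[LiSe]{LiSe} M. W. Liebeck and G. M. Seitz, \emph{Unipotent and nilpotent classes in simple algebraic groups and Lie algebras}, Math. Surveys Monogr. 180, Amer. Math. Soc., 2012.

\bibitem[LiSh1]{LiSh1} M. W. Liebeck and A. Shalev, Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks, \emph{J. Algebra} \textbf{276} (2004), 552--601.

\bibitem[LiSh2]{LiSh2} M. W. Liebeck and A. Shalev, Character degrees and random walks in finite groups of Lie type, \emph{Proc. London Math. Soc.} \textbf{90} (2005), 61--86.

\bibitem[LW]{LW} L. Louder and H. Wilton, Stackings and the $W$-cycles conjecture, \emph{Canad. Math. Bull.} \textbf{60} (2017), 604--612.

\bibitem[LuSr]{LuSr} G. Lusztig and B. Srinivasan, The characters of the finite unitary groups, \emph{J. Algebra} \textbf{49} (1977), 167--171.

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

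\bibitem[MSP]{MSP} T. W. M\"uller and J.-C. Schlage-Puchta, Character theory of symmetric groups, subgroup growth of Fuchsian groups, and random walks, \emph{Adv. Math.} \textbf{213} (2007), 919--982.

\bibitem[Re]{Re} M. Reeder, Thomae's function on a Lie group, \emph{Pacific J. Math.} \textbf{322} (2023), 139--169.

\bibitem[ST]{ST} Y. Shomroni and N. Ta Shma, Probabilistic Hanna Neumann conjectures, arXiv:2601.00053.

\bibitem[St]{St} R. Steinberg, Regular elements of semisimple algebraic groups, \emph{Publ. Math. IH\'ES} \textbf{25} (1965), 49--80.

\bibitem[Vi]{Vi} E. B. Vinberg, The asymptotic semigroup of a semisimple Lie group, in \emph{Semigroups in algebra, geometry and analysis}, de Gruyter, 1995, 293--310.

\bibitem[Wa]{Wa} G. E. Wall, On the conjugacy classes in the unitary, symplectic and orthogonal groups, \emph{J. Austral. Math. Soc.} \textbf{3} (1963), 1--62.

\end{thebibliography}

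\end{document}
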